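# The scaling limit of the minimum spanning tree of the hypercube and of high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random minimum spanning tree of the hypercube, and of the discrete torus in high dimensions, has the same Gromov–Hausdorff–Prokhorov scaling limit as that of the complete graph. We also prove that the critical percolation clusters of these graphs converge, as measured metric spaces, to the continuum random graph of Addario-Berry, Broutin and Goldschmidt. Both results hold for all transitive graphs that satisfy a slightly strengthened triangle condition.

## 1. Introduction

### Previous results

Consider $G(n,1/n+\lambda n^{-4/3})$. Aldous [Al] showed that its component sizes, divided by $n^{2/3}$, converge in $\ell^2$ to a sequence $\mathbf Z_\lambda$. With distances divided by $n^{1/3}$, the components converge to a sequence $\mathcal G_\lambda$ of compact measured metric spaces [ABG1, ABGM]. Addario-Berry, Broutin and Goldschmidt [ABG2] gave explicit constructions of these spaces. They predicted that the same limit describes critical percolation on high-dimensional tori.

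Building on this and on [ABR], Addario-Berry, Broutin, Goldschmidt and Miermont [ABGM] studied the minimum spanning tree (MST) of $K_n$ with i.i.d. weights. With distances divided by $n^{1/3}$ and the uniform probability measure, it converges in the Gromov–Hausdorff–Prokhorov (GHP) topology to a random real tree $\mathcal M$ of Minkowski dimension 3. They conjectured that $\mathcal M$ is the limit for a wide range of high-dimensional graphs.

The best results I know on these two predictions are the following.

* Addario-Berry and Sen [AS] proved convergence to $\mathcal M$ for random 3-regular graphs. For the hypercube and the torus, I know of no earlier determination of even the order of the diameter of the MST. On $\mathbb Z^d$ in high dimensions, the minimal spanning forest was very recently shown to be disconnected [MSF].
* Blanc-Renaudie, Broutin and Nachmias [BBN] proved convergence to $\mathcal G_\lambda$ for the hypercube and some other graphs of diverging degree.
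* For high-dimensional tori, Blanc-Renaudie and Nachmias [BN] proved convergence of the cluster sizes, and announced the metric statement for a separate paper. Blanc-Renaudie and Hutchcroft [BH] found the scaling limit of large critical clusters of $\mathbb Z^d$.

### Results

Let $G=G_n$ be connected vertex-transitive simple graphs with $V\to\infty$ vertices, degree $m$ and a root $o$. The MST $\mathcal T$ has the same law for all continuous i.i.d. weights, so we take the weights $w_e$ exponential with mean $m$. The edges with $w_e\le t$ form a percolation $G_t$ with parameter $p=1-e^{-t/m}$. Its components are the *$t$-clusters*.

Let $T_t(u,v)=\mathbb P(u\leftrightarrow v\text{ in }G_t)$. This matrix is positive semidefinite, and its row sum is the mean cluster size $\chi(t)$. Write $T_t=\chi(t)J+R_t$, where $J$ has all entries $1/V$. Let $D$ be the adjacency matrix divided by $m$, and put $\beta(t)=(DT_t^3)(o,o)$.

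**Hypothesis (H).** There are constants $\xi,b\in(0,1]$ and $M<\infty$ such that, with $t_*$ defined by $\chi(t_*)=bV^{1/3}$,
$$\operatorname{tr}R_t^{3+\xi}\le MV\quad\text{for all }t\le t_*,\qquad\text{and}\qquad \beta(t_*)\le\beta_0 .$$
Here $\beta_0\le 1/100$ is an absolute constant, fixed in Lemma 3.2.

Hypothesis (H) holds for:

1. the hypercube $\{0,1\}^d$, the complete graph, and all Hamming graphs $K_q^d$;
2. the nearest-neighbour torus $\mathbb Z_n^d$, for large fixed $d$;
3. the sufficiently spread-out torus $\mathbb Z_n^d$, for every fixed $d>6$.

Indeed, for these graphs and small $b$, Borgs, Chayes, van der Hofstad, Slade and Spencer [BCHSS, Theorem 1.3 and Sections 5–6] prove that for $t\le t_*$,
$$T_t^3(u,v)\le \mathbf 1_{u=v}+C/m+10\chi(t)^3/V,\qquad \hat T_t(k)\le C/(1-\hat D(k)).$$
The first bound controls $\beta$. On tori, $1-\hat D(k)\ge c|k|^2$, so the second gives the trace bound with $\xi=1/4$. On Hamming graphs, $1-\hat D(k)\ge j/d$, where $j$ is the number of nonzero coordinates of $k$. For uniform $k$ this number is binomial, so $\mathbb E[(d/j)^4;j\ge1]\le C$.

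**Theorem A.** *Under (H), there are $a_n\asymp V^{1/3}$ such that $\mathcal T$, with graph distance divided by $a_n$ and the uniform probability measure, converges in law to $\mathcal M$ in the GHP topology. If $m\to\infty$, one may take $a_n=V^{1/3}$.*

For example, the MST of $\{0,1\}^d$, rescaled by $2^{-d/3}$, converges to $\mathcal M$.

**Theorem B.** *Under (H), there are $t^c_n=t_*+O(V^{-1/3})$, $\omega_n\asymp V^{-1/3}$, $v_n\asymp V^{2/3}$ and $a_n'\asymp V^{1/3}$ with the following property. Let $\lambda_n\to\lambda$. Order the clusters at time $t_n^c+\lambda_n\omega_n$ by size, divide their graph distances by $a_n'$, and divide their counting measures by $v_n$. This sequence converges in law to $\mathcal G_\lambda$ for the metric $(\sum_i d_{\rm GHP}^4)^{1/4}$. If $m\to\infty$, one may take $\omega_n=V^{-1/3}$, $v_n=V^{2/3}$ and $a'_n=V^{1/3}$.*

On tori, [BN] shows that there are constants $\mathbf C,\mathbf C'$ such that $p=p_c(\mathbb Z^d)+\mathbf C\lambda V^{-1/3}$ lies in this window, and the cluster sizes times $\mathbf C'V^{-2/3}$ converge to $\mathbf Z_\lambda$. The law of $c\mathbf Z_\lambda$ determines $(c,\lambda)$, because the entries of $\mathbf Z_\lambda$ above $\varepsilon$ sum to $\sqrt{2/(\pi\varepsilon)}+\lambda+o_P(1)$ as $\varepsilon\to0$ [JS]. Hence Theorem B holds at these $p$. In particular **the clusters of the torus at $p_c(\mathbb Z^d)$ converge to $\mathcal G_0$**, as predicted in [ABG2].

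For bounded degree I do not prove that $a_n/V^{1/3}$ and $a_n'/V^{1/3}$ converge. Explicit formulas for them are given in Section 5.

### Method

On $K_n$, the analysis of the MST uses a detailed description of the whole supercritical phase. Section 3, the main new step, avoids any such description. It runs Prim's algorithm through *subcritical* clusters of increasing scales, and shows that every vertex is close in $\mathcal T$ to a large cluster.

Section 4 shows that large clusters merge at rates proportional to the product of their sizes. The idea of deducing this from the spectrum of the matrix of contacts is due to [BN]. Section 5 treats the critical window by sprinkling on subcritical clusters, as in [BBSW, BBN]. Section 6 identifies the mass measure of $\mathcal T$. We identify each limit by showing that it does not depend on the graph sequence, and then taking $G=K_n$.

## 2. Preliminaries

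Constants $c,C$ may depend on $\xi,b,M$ unless they are called absolute. Paths are self-avoiding, and we ignore integer parts.

Let $t_\Lambda$ be the time at which $\chi=V^{1/3}/\Lambda$. A *window time* is a deterministic sequence $t=t_*+O(V^{-1/3})$. Constants in statements about window times may depend on the implied constant. "With high probability (whp) as $\Lambda\to\infty$" means that $n\to\infty$ first.

Let $Q(y)$ be the cluster of $y$. Let $Q_A(y)$ be its cluster after the vertex set $A$ is deleted, and put $\chi_A(y)=\mathbb E|Q_A(y)|$. Given that $A$ is a cluster, the edges not touching $A$ are unconditioned. A *green set of intensity $h$* contains each vertex independently with probability $1-e^{-h}$.

The BK and tree-graph inequalities [AN] give
$$\mathbb E[|Q(y)|;u\in Q(y)]\le\chi T^2(y,u),\qquad \mathbb E|Q_A(y)|^k\le(2k-3)!!\,\chi_A(y)\chi^{2k-2},\tag{1}$$
$$\mathbb E\, e^{\theta|Q_A(y)|/\chi^2}\le1+2\theta\chi_A(y)/\chi^2\qquad(0\le\theta\le1/4),\tag{2}$$
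$$\chi_A(v)\ge\chi\,(1-T1_A(v)),\qquad \mathbb E\langle1_{Q},DT1_{Q}\rangle\le\beta\chi_A(y)\quad\text{for }Q=Q_A(y).\tag{3}$$
Deleting a cluster can only decrease the expected sum of $|Q|^k$ over the others. Therefore
$$\operatorname{Var}\sum_Q|Q|^k\le V\,\mathbb E|Q(o)|^{2k-1}\le C_kV\chi^{4k-3}.\tag{4}$$
Russo's formula reads $\chi'=\mathbb E\sum_{u\in Q(o)}\sum_vD(u,v)\chi_{Q(o)}(v)$. With (3), this gives
$$(1-\beta)\chi^2\le\chi'\le\chi^2.\tag{5}$$
So for $t\le t_*$ we have $t_*-t\le2/\chi(t)$ and $1-1/\chi(t)\le t\le1/(1-\beta(t))$.

An *$r$-arm* from $v$ is an open path of length at least $r$ starting at $v$. Let $\alpha(r)$ be the probability that one exists.

**Lemma 2.1.** *Let $1\le r\le\chi(t_*)$ and $t\le t_*+1/r$. With an absolute constant $C$,*
$$\mathbb P(|Q(o)|\ge r^2)\le C/r,\qquad \mathbb E[|Q(o)|\wedge r^2]\le Cr,\qquad \alpha(r)\le C/r.\tag{6}$$
*The expected number of clusters containing a path of length $7r$ is at most $CV/r^3$. The expected number of such clusters of size at most $j$ is at most $CVj/r^5$.*

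*Proof.* We use the entropy method of [DM, Hu2]. Take $t=t_*+1/r$ and $s$ with $\chi(s)=r$, so that $t-s\le3/r$. Explore $Q(o)$ until $r^2$ vertices are found. At time $s$ this queries at most $mr$ edges on average, and each has relative entropy at most $(t-s)^2/(mt)$. Relative entropy dominates squared Hellinger distance, so
$$\mathbb P_t(|Q|\ge r^2)\le2\mathbb P_s(|Q|\ge r^2)+C/r\le C'/r.$$
Summing gives the second bound.

For arms we adapt the recursion of [KN]. A $3r$-arm has $r$ middle vertices $z$, each reached from $o$ by an $r$-arm and having a disjoint $r$-arm of its own. Condition on the set of vertices connected to green, and apply BK outside it. This gives
$$\mathbb P(3r\text{-arm},\ Q(o)\text{ has no green})\le\frac{\alpha(r)}r\,\mathbb E[|Q|e^{-h|Q|};r\text{-arm}]\le\frac{\alpha(r)^2}{rh}.\tag{7}$$
Thus $\alpha(3r)\le C\sqrt h+\alpha(r)^2/(rh)$ for $h\ge r^{-2}$. If $\alpha(r)\le B/r$, take $h=B^{4/3}/r^2$. Then $\alpha(3r)\le(C+1)B^{2/3}/r\le B/(3r)$ for large $B$, and induction proves (6).

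A path of length $7r$ has $r$ vertices with two disjoint $3r$-arms. The last two claims follow from BK and from (7) with $h=1/j$. ∎

**Lemma 2.2.** *Let $t\le t_*$, and let $\ell(u,v)$ be the length of the longest open path from $u$ to $v$. Then $\sum_v\mathbb E[\ell(o,v)^k;o\leftrightarrow v]\le C_k\chi^{k+1}$. For $L\ge5$,*
$$\mathbb P(\text{some cluster has size}>L\chi^2\text{ or a path of length}>L\chi)\le C(V/\chi^3)e^{-cL}.\tag{8}$$

*Proof.* BK gives $\sum_v\mathbb E[\binom{\ell(o,v)}k;o\leftrightarrow v]\le\chi^{k+1}$. Hence $\sum_v\mathbb E[(1+\frac1{2\chi})^{\ell(o,v)};o\leftrightarrow v]\le2\chi$, which gives the moments.

A path of length $L\chi$ contains $\chi^2$ pairs $(u,v)$ that are joined by a path of length at least $(L-4)\chi$, with disjoint $\chi$-arms at both ends. The expected number of such pairs is at most $CV\chi^{-1}e^{-cL}$. This bounds long paths. The bound on sizes follows from (2). ∎

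**Lemma 2.3.** *At window times, $\chi\le CV^{1/3}$, and the longest open path has expected length at most $CV^{1/3}$.*

*Proof.* Use (6) with $r=cV^{1/3}$. The longest path has expected length at most $2r+V\alpha(r)^2$. The largest cluster has expected size at most $r^2+CV/r$.

Let $k$ be the least integer with $\mathbb P(\max|Q|\ge k)\le1/e$, so $k\le CV^{2/3}$. By [Hu1, Theorem 2.2], $\mathbb P(|Q(o)|\ge xk)\le e^{1-x/9}\,\mathbb P(|Q(o)|\ge k)$ for $x\ge1$. Thus $\chi\le C\,\mathbb E[|Q(o)|\wedge k]\le CV^{1/3}$. ∎

**Lemma 2.4.** *For $t\le t_*$ we have $T^3(u,v)\le C$ and $\operatorname{tr}R^4\le CV^{4/(3+\xi)}$. With $\delta=C(\chi^3/V+\chi^{-\xi/6})$,*
$$T^4(o,o)\le\delta\chi,\qquad \|T^2DT1_A\|_\infty\le\delta L\chi^2\quad\text{if }|A|\le L\chi^2,\ L\ge1.\tag{9}$$
*If $m\to\infty$ and $\chi=o(V^{1/3})$, then $\beta\to0$ and $(D^2T^3)(o,o)\to0$.*

*Proof.* Each entry of an automorphism-invariant matrix is bounded by its trace norm divided by $V$. The first three bounds then follow from (H) and $\|R\|\le\chi$.

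Next, $T^2DT=\chi^3J+X$ with $X=R^2DR$. Hölder's inequality for Schatten norms gives $\operatorname{tr}|X|^{1+\xi/3}\le MV$. Splitting the singular values of $X$ at $|A|^{1/4}$ gives $\|X1_A\|_\infty\le|A|^{3/4}+M|A|^{1-\xi/12}$.

Finally, $\operatorname{tr}D^2=V/m$. Splitting the eigenvalues of $R$ at any $H>0$ gives $|\operatorname{tr}D^iR^3|/V\le H^3m^{-1/2}+MH^{-\xi}$ for $i=1,2$. ∎

**Blobs and routes.** Given $s<t$, call the $s$-clusters *blobs*. A *link* is an edge of weight in $(s,t]$ between different blobs. A *route* from $u$ to $v$ is a sequence of distinct blobs joined by specified links, with $u$ in the first blob and $v$ in the last. Each blob spans a subtree of $\mathcal T$, so every path of $\mathcal T$ inside a $t$-cluster follows a route.

Given that $A$ is a blob, the expected number of vertices $t$-connected to it is at most $|A|(1+(t-s)\chi(t))$. By BK,
$$\mathbb E\big[\#\{(u,v)\text{ with a route through }A\}\mid A\text{ is a blob}\big]\le|A|^2\big(1+(t-s)\chi(t)\big)^2.\tag{10}$$
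If $s<t$ are window times and $\eta$ is small, (6) and Lemma 2.3 then give
$$\mathbb E\,\#\{(u,v)\text{ with a route through a blob of size}<\eta V^{2/3}\}\le C\sqrt\eta\,V^{4/3}.\tag{11}$$

## 3. Every vertex is close to a large cluster

For an oriented edge $e$, let $U(e)$ be the cluster of its tail formed by the edges lighter than $e$. Then $e\in\mathcal T$ exactly when its head is not in $U(e)$. For an oriented path $\gamma$ in $\mathcal T$, put
$$U(\gamma)=\bigcup_{e\in\gamma}U(e),\qquad h_\gamma(v)=\max\{w_e:e\in\gamma,\ v\in U(e)\}.$$

The *invasion* from $x$ (Prim's algorithm) repeatedly adds the lightest edge leaving the current set. It uses only edges of $\mathcal T$, and it completes each $t$-cluster before entering another.

If $\gamma$ runs from $x$ to $z$, then $U(\gamma)$ is the set invaded before $z$. Indeed, $U(e)$ is invaded before $e$ is accepted. Conversely, let $v\notin\gamma$ be invaded before $z$, and consider the heaviest edge of the branch from $\gamma$ to $v$. It was preferred to an edge of $\gamma$ beyond the branch point. So $v\in U(e)$, where $e$ is the heaviest edge of $\gamma$ beyond that point.

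**Theorem 3.1.** *There is an absolute $c_0\in(0,1)$ with the following property. Let $t=t_\Lambda$, $\chi=\chi(t)$ and $F=\Lambda^{1/10}$. Whp as $\Lambda\to\infty$:*

* *every $t$-cluster has size at most $F\chi^2$ and tree diameter at most $F\chi$;*
* *every vertex is joined to a $t$-cluster of size at least $c_0\chi^2$ by a path $\gamma\subset\mathcal T$ with*
$$|\gamma|\le F\chi,\qquad|U(\gamma)|\le F\chi^2,\qquad\sum_{v\in U(\gamma)}(h_\gamma(v)-t)_+\le F\chi.\tag{12}$$

The first statement follows from (8). For the second, put $\zeta=10^{-3}$ and consider the *scales* $\chi=2^{-j}V^{1/3}/\Lambda$, $j\ge0$, that are at least $V^\zeta$. At a given scale, let $t$ be the time with $\chi(t)=\chi$, and set
$$L=(V/\chi^3)^{\xi\zeta/200},\qquad t^+=t+4L/\chi,\qquad k=c_0L\chi^2/32.$$
For large $\Lambda$, the number $L$ is large and $\delta\le L^{-30}$ at every scale.

Call a vertex *ready* if its $t^+$-cluster has more than $k$ vertices. Call a set $Q$ *good* if, with $T=T_t$,
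$$|Q|\ge c_0\chi^2,\qquad\langle1_Q,DT1_Q\rangle\le|Q|/4,\qquad\langle D1_Q,T^2D1_Q\rangle\le\chi^3/L^2.$$
We show that an invasion from a ready vertex soon finds a good cluster, and that the vertices of a good cluster are ready at the next scale.

**Lemma 3.2.** *There are absolute $c_0,c_2,\beta_0\in(0,1/2)$ such that, for large $\Lambda$, all $y$ and all $|A|\le L\chi^2$,*
$$\mathbb P(Q_A(y)\text{ is good})\ge c_2\chi_A(y)/\chi^2-L^{-3}/\chi.$$

*Proof.* We may assume $\chi_A(y)\ge\chi L^{-3}$. Write $Q=Q_A(y)$ and let $s\in[t-1/(2\chi),t]$. The logarithmic derivatives of $\chi$ and $\chi_A(y)$ are at most $\chi$, so at time $s$ both are at least half their values at $t$.

If $T1_B(v)\le1/2$, then (3) gives $\mathbb E_s|Q_B(v)|\ge\chi/4$. Apply $x\le x\wedge j+x^2/j$ and (6), with $j$ a small multiple of $\chi^2$. This gives $\mathbb E_s|Q_B(v)|^2\ge c\chi^3$ with $c$ absolute. Using this with $B=A\cup Q$ in Russo's formula,
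$$\frac d{ds}\mathbb E_s|Q|^2\ge c\chi^3\,\mathbb E_s\sum_{u\in Q}\Big[1-4DT1_Q(u)-\min\{1,4DT1_A(u)\}\Big].$$
By (3), the first two terms contribute at least $\chi_A(y)/4$ to the expectation. By (1), (6) and (9), with $j=\chi^2L^{-10}$, the third costs at most
$$\mathbb E[|Q|\wedge j]+4\chi\,T^2DT1_A(y)/j\le C\chi L^{-5}.$$
Integrating over $s$ gives $\mathbb E|Q|^2\ge c_1\chi^2\chi_A(y)$ with $c_1$ absolute.

Under the size-biased law of $Q$, the variable $|Q|/\chi^2$ thus has mean at least $c_1$, and second moment at most 3. By Paley–Zygmund, it exceeds $c_0=c_1/2$ with probability at least $c_1^2/12$. It exceeds $12/c_1$ with probability at most $c_1^2/48$. By (3), the second condition for goodness fails with size-biased probability at most $4\beta_0$, which we make smaller than $c_1^2/48$.

Undoing the bias, the first two conditions hold with probability at least $c\chi_A(y)/\chi^2$. By the tree-graph and Markov inequalities, the third fails with probability at most $L^2\chi_A(y)T^4(o,o)/\chi^3\le L^2\delta\chi_A(y)/\chi^2$. ∎

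**Lemma 3.3.** *Given that a good set $Q$ is a $t$-cluster, its cluster at time $t+L/\chi$ has more than $c_0L\chi^2/8$ vertices, except with probability at most $2e^{-c_0L/8}$.*

*Proof.* We first prove an inequality of Janson type, by the method of Boppana and Spencer [BS]. Take percolation on any finite graph, with independent green vertices and independent marked vertices. Let $N$ count the clusters that contain both kinds. We claim
$$\mathbb P(N=0)\le e^{-\mathbb EN}.\tag{13}$$
Enumerate the vertices as $z_1,z_2,\dots$. Let $S_i$ be the union of the clusters of the green vertices among $z_1,\dots,z_i$. Let $E_i$ be the decreasing event that $S_i$ has no mark. Let $g_i(S)$ be the probability that $z_i$ is green and $Q_S(z_i)$ has a mark. This is decreasing in $S$, so by Harris's inequality
$$\mathbb P(E_i^c\mid E_{i-1})=\mathbb E[g_i(S_{i-1})\mid E_{i-1}]\ge\mathbb E\, g_i(S_{i-1}).$$
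The right sides sum to $\mathbb EN$, which proves (13).

Apply (13) to $G_t\setminus Q$ with green intensity $h=\chi^{-2}$. Put $f=D1_Q$. The edges from $Q$ that open by time $t+L/\chi$ can be generated by placing a Poisson number of marks, of mean $Lf(v)/\chi$, at each $v\notin Q$. By (1) and (3),
$$\mathbb P(Q_Q(v)\text{ has a green vertex})\ge h\chi_Q(v)-h^2\chi^3/2\ge(\tfrac12-T1_Q(v))/\chi.$$
Apply $\mathbf 1_{Y\ge1}\ge Y-\binom Y2$ to the number $Y$ of marks in each cluster. This gives
$$\mathbb EN\ge\frac L{\chi^2}\Big(\frac{|Q|}2-\langle f,T1_Q\rangle\Big)-\frac{L^2}{2\chi^3}\langle f,T^2f\rangle\ge\frac{c_0L}4-\frac12.$$
A cluster of size at most $c_0L\chi^2/8$ has no green vertex with probability at least $e^{-c_0L/8}$. Comparing this with (13) proves the lemma. ∎

**Lemma 3.4.** *Except with probability $C(V/\chi^3)e^{-cL}$, every ready vertex $x$ whose $t$-cluster has size at least $c_0\chi^2/4$ is joined to a good $t$-cluster by a path $\gamma\subset\mathcal T$ with*
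$$\text{all weights}\le t^+,\qquad|U(\gamma)|\le k,\qquad|\gamma|\le CL^5\chi.$$
*The same holds for all ready $x$, except with probability $CVe^{-cL}$.*

*Proof.* Let $Q_1\ni x,Q_2,\dots$ be the $t$-clusters absorbed by the invasion from $x$. Stop when one is good or their total size exceeds $k$. If $x$ is ready, all accepted edges have weight at most $t^+$.

When a cluster is absorbed, its edges to unexplored vertices are known only to be $t$-closed. So the number of steps after the first is at most a variable dominated by $\mathrm{Bin}(mk,4L/(m\chi))$. It is less than $L^2\chi$, except with probability $e^{-L^2\chi}$.

Given the past, $Q_i$ has the law of $Q_A(y)$, where $A$ is the set already absorbed and $y$ is the entry vertex. With $\theta=c_2/2$, (2) and Lemma 3.2 give
$$\mathbb E\big[e^{\theta|Q_i|/\chi^2};Q_i\text{ not good}\mid\text{past}\big]\le1+L^{-3}/\chi.$$
Hence, given $Q_1$, the probability of exceeding size $k$ within $L^2\chi$ further steps without finding a good cluster is at most $e^{1+\theta|Q_1|/\chi^2-\theta k/\chi^2}$.

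By (2), $\mathbb E[e^{\theta|Q_1|/\chi^2};|Q_1|\ge c_0\chi^2/4]\le C/\chi$. If $x$ fails, so does every vertex of $Q_1$. So some $x$ with $|Q_1|\ge c_0\chi^2/4$ fails with probability at most $CV\chi^{-3}e^{-cL}$. A plain union bound handles all ready $x$.

It remains to bound $|\gamma|$. Put $u=4L/\chi$. Call a $t$-cluster *small* if its size is at most $j=c\chi^2/L^2$, where $c$ is chosen so that $u\,\mathbb E[|Q|\wedge j]\le1/2$. The path $\gamma$ meets at most $CL^3$ clusters that are not small.

Consider chains of $L$ distinct small clusters joined by $t^+$-open edges. Require a further $t^+$-open edge at each end, followed by a $t^+$-open $(1/u)$-arm, with the two arms disjoint and avoiding the chain. Sum over the clusters one at a time, and use BK for the arms. The expected number of such chains is at most
$$Vu\,2^{-L}\alpha_{t^+}(1/u)^2\le CVu^32^{-L}.$$
So, up to the stated error, there is no such chain. By (8), we may also assume that no $t$-cluster has a path longer than $L\chi$. Then $|\gamma|\le2/u+CL^3\cdot L\cdot L\chi$. ∎

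The next lemma starts the induction.

**Lemma 3.5.** *At the smallest scale, whp the invasion from every vertex meets a ready vertex within $2V^{1/4}$ steps.*

*Proof.* Here $\chi\le2V^\zeta$ and $k\le V^{3\zeta}$. Let $s<t_*$ satisfy $\chi(s)=\hat\chi:=V^{1/12+4\zeta}$. In this proof $T$, $Q_A$ and $\chi_A$ refer to time $s$. For $V^{1/4}\le|A|\le2V^{1/4}$, put
$$\Psi(A)=\sum_{u\in A,\,v\notin A}D(u,v)\,\mathbb P(|Q_A(v)|>k).$$
Decompose a path at its last exit from $A$ and apply BK. This gives
$$\hat\chi|A|-\langle1_A,T1_A\rangle\le2\sum_{u\in A,\,v\notin A}T1_A(u)D(u,v)\chi_A(v).$$
By (2), $\chi_A(v)\le k+1+V^\zeta\hat\chi^2\,\mathbb P(|Q_A(v)|>k)$. Since $T^2\le T^3\le C$ entrywise, we have $\|T1_A\|_\infty\le C|A|^{1/2}$, and
$$\langle1_A,T1_A\rangle\le|A|^{2/3}\langle1_A,T^31_A\rangle^{1/3}\le C|A|^{4/3}.$$
As $k|A|^{1/3}=o(\hat\chi)$, we get $\Psi(A)\ge c|A|^{1/2}/(V^\zeta\hat\chi)\ge cV^{1/24-5\zeta}$.

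Let the invasion absorb whole $t^+$-clusters until it has a set $A$ of at least $V^{1/4}$ vertices. Reveal each $t^+$-cluster as follows. Reveal the $s$-cluster of the entry vertex. Then test boundary edges one at a time for being $t^+$-open, and reveal the $s$-cluster behind each open one. A test *succeeds* if it reveals an $s$-cluster larger than $k$.

If no ready vertex is met, then no test succeeds, $|A|\le2V^{1/4}$, and every edge $uv$ leaving $A$ has been tested. When $uv$ was tested, the revealed set was contained in $A$. Since $t^+-s\ge1/\chi$, its conditional success probability was at least $\mathbb P(|Q_A(v)|>k)/(2m\chi)$.

So on this event the conditional success probabilities sum to at least $cV^{1/24-6\zeta}$, and there is no success. This has probability at most $\exp(-cV^{1/24-6\zeta})$. Take a union bound over the starting vertex. ∎

*Proof of Theorem 3.1.* The expected number of good clusters at scale $\chi$ is at most $CV/\chi^3$. By Lemma 3.3, all their vertices are ready at scale $2\chi$, except with probability $C(V/\chi^3)e^{-cL}$. These errors, and those of Lemmas 3.4 and 3.5, have a sum over all scales that vanishes as $n\to\infty$ and then $\Lambda\to\infty$.

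From any vertex, move to a ready vertex at the smallest scale, and then to a good cluster at each scale in turn. Every oriented edge of the resulting tree path belongs to one of these pieces. So the three quantities in (12) are subadditive over the pieces.

The piece at scale $\chi$ contributes at most $CL^5\chi$, $L\chi^2$ and $4L^2\chi$ respectively. These form geometric series dominated by the top scale, where $CL^5\ll F$.

The first piece contributes $O(V^{1/4}\log V)$, because whp $\mathcal T$ has no edge heavier than $C\log V$. Indeed, a connected transitive graph is $m$-edge-connected by Mader's theorem. It therefore has $O(V^{2j})$ cuts with at most $jm$ edges [Ka], and a union bound shows that $G_{C\log V}$ is connected whp. ∎

## 4. Contacts between clusters

Put $\Delta(A,B)=\langle1_A,D1_B\rangle$. Two clusters $A,B$ merge at rate $\Delta(A,B)$.

**Proposition 4.1.** *There are $\kappa=\kappa_n\in[1/2,1]$, tending to 1 if $m\to\infty$, such that for every window time $t$ and every $\varepsilon>0$,*
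$$\max\big|\Delta(A,B)-\kappa|A||B|/V\big|=o_P(V^{1/3}).$$
*The maximum is over distinct $t$-clusters of size at least $\varepsilon V^{2/3}$.*

We first prove an averaged version well below the window. Fix $\theta\in(\frac1{3+\xi},\frac13)$. Let $\chi(t_1)=\chi=V^\theta$ and $\chi(t_2)=\chi/2$, and define $\kappa=1/(\chi\,(t_1-t_2))$. By (5), $1-\beta(t_1)\le\kappa\le1$.

**Lemma 4.2.** *Summing over distinct $t_1$-clusters,*
$$\mathbb E\sum_{A\ne B}|A||B|\,\big|\Delta(A,B)-\kappa|A||B|/V\big|=o(V\chi^2).\tag{14}$$

*Proof.* **Step 1: a second moment.** For fixed $\eta\in(0,1)$ and large $n$, we claim
$$\mathbb E\sum_{A\ne B:\ |A|,|B|\ge\eta\chi^2}\Delta(A,B)^2\le C\eta^{-1/2}\chi^2.\tag{15}$$
Let $X(u,v)=\mathbb P(u\leftrightarrow v,\ |Q(u)|\ge\eta\chi^2)$. By BK, the left side is at most $\operatorname{tr}(XDXD)\le\|X\|_{HS}^2$. Use a green set of intensity $1/(\eta\chi^2)$, the tree-graph inequality and (6). They give $X\le C(\sqrt\eta\chi)^{-1}T^2$ entrywise. Therefore
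$$\|X\|_{HS}^2\le C(\sqrt\eta\chi)^{-1}\big(\chi^3+\|X\|_{HS}\|R^2\|_{HS}\big).$$
Since $\|R^2\|_{HS}=o(\chi^2)$ by Lemma 2.4, (15) follows. The same proof applies when the susceptibility is any fixed multiple of $V^\theta$.

**Step 2: truncation.** Let $r$ be large, and let the blobs be the clusters at the time $s$ with $\chi(s)=\chi_0=\chi/r$. We make all estimates for fixed $r$. We then let $r\to\infty$ so slowly that errors which vanish for fixed $r$ remain negligible. Set
$$N=V/\chi_0^3,\qquad x_i=|i|/\chi_0^2,\qquad K_{ij}=\mathbf 1_{i\ne j}\Delta(i,j)/\chi_0,\qquad q=(t_1-s)\chi_0\le\frac1{1-\beta_0}.$$
Extend $x$, $K$ and other arrays additively to sets of blobs. By (4), $\|x\|^2/N\to1$ in $L^2$. Likewise $\sum_Ax_A^2/(rN)\to1$ in $L^2$, where $A$ ranges over $t_1$-clusters.

Let $I=\{i:r^{-3}\le x_i\le r^3\}$, and put $W_{ij}=\min\{K_{ij},r^9/N\}$ for $i,j\in I$. By (1), (6) and (15),
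$$\mathbb E\sum_{i,j\in I}K_{ij}^2\le Cr^{3/2},\qquad \mathbb E\sum_{i\notin I}x_i^2+\mathbb E\sum_{i,j\in I}x_i(K-W)_{ij}x_j\le Cr^{-3/2}N.\tag{16}$$
Let $H$ be the random graph on $I$ with edge probabilities $1-e^{-qW_{ij}}$, obtained by thinning the graph of links. Write $S$ for its components. For a blob $i$, let $A_i$ be its $t_1$-cluster and $S_i$ its $H$-component, with $S_i=\emptyset$ if $i\notin I$.

A pair connected at time $t_1$ but not in $H$ has a route through a discarded blob or a discarded link. Apply (10) to a discarded blob. For a discarded link, condition on the two blobs it joins and use BK in the same way. By (16),
$$\mathbb E\Big[\sum_Ax_A^2-\sum_Sx_S^2\Big]\le Cr^2\cdot r^{-3/2}N=o(rN).\tag{17}$$
We also have
$$\mathbb E\sum_{i,j:\,A_i\ne A_j}x_ix_j\big(K_{A_iA_j}-W_{S_iS_j}\big)\le Cr^{3/2}N=o(r^2N).\tag{18}$$
To see this, consider a contact between blobs $i'\subset A_i$ and $j'\subset A_j$. If the pair $(i,i')$ is counted in (17), condition on $A_i$ and sum over the other side. This costs a factor $\chi/\chi_0=r$. The case of $(j,j')$ is symmetric. Otherwise the contribution is $(K-W)_{i'j'}$, which is bounded as for a discarded link.

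**Step 3: the graph $H$.** Fix $r$ and condition on the blobs. From now on $x$ is restricted to $I$. Whp $|I|=O(N)$, and all entries of $W$ are $O(1/N)$. For fixed $k$,
$$\mathbb P(d_H(i,j)=k)\le(qW)^k_{ij},\qquad\sum_{i,j}\big[(qW)^k_{ij}-\mathbb P(d_H(i,j)=k)\big]=O(1).\tag{19}$$
Indeed, walks with a repeated vertex have total weight $O(1)$. Also, given that a path of length $k$ is present, a second path of length at most $k$ joins its ends with probability $O(1/N)$.

Let $\rho$ be the top eigenvalue of $W$, with unit eigenvector $\varphi\ge0$. From $\rho\varphi_i\le r^9\|\varphi\|_1/N$ we get $\langle x,\varphi\rangle^2\ge\rho r^{-15}N$. By (19), for each fixed $k_0$, whp
$$\sum_{k\le k_0}\langle x,(qW)^kx\rangle\le\mathbb E\Big[\sum_Ax_A^2\ \Big|\ \text{blobs}\Big]+O(1)\le2rN.$$
Each term with even $k$ is at least $(q\rho)^k\langle x,\varphi\rangle^2$. Taking $k_0$ large shows that $q\rho\le1-c_r$ whp, for some $c_r>0$.

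Thus $P=\sum_{k\ge0}(qW)^k$ converges geometrically, and its off-diagonal entries are $O(1/N)$. In particular, given that two disjoint paths of bounded length are present, they lie in the same component with probability $O(1/N)$. Apply the argument for (19) to one path, and then to two paths. For any symmetric $E$ determined by the blobs, with entries $O(1/N)$, this gives
$$\mathbb E\Big[\sum_Sx_S^2\,\Big|\,\text{blobs}\Big]=\langle x,Px\rangle+o(N),\qquad\mathbb E\Big[\sum_{S\ne S'}E_{SS'}^2\,\Big|\,\text{blobs}\Big]=\operatorname{tr}(EPEP)+o(1).\tag{20}$$

**Step 4: the spectrum.** Expand $(\operatorname{tr}W^4)^k$. The terms with a repeated blob contribute $O(1/N)$. By BK, the others have total expectation at most
$$\big(\operatorname{tr}(DT_s)^4/\chi_0^4\big)^k\le(\operatorname{tr}T_s^4/\chi_0^4)^k=1+o(1).$$
As $k$ is arbitrary, $\operatorname{tr}W^4\le1+o_P(1)$.

Now let $r\to\infty$ slowly. By (17) and (20), $\langle x,Px\rangle=(1+o_P(1))rN$. This forces $q\rho\to1$, so $\rho\ge0.98$ whp. The trace bound then shows that all other eigenvalues of $qW$ have modulus at most $2/3$. Hence
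$$P=\frac{\varphi\varphi^{\mathsf T}}{1-q\rho}+P',\qquad\|P'\|\le3.$$
With $y=\langle x,\varphi\rangle^2/N$, it follows that $(1-q\rho)/y=(1+o_P(1))/r$.

Repeat this with $t_2$ in place of $t_1$, keeping the same $W$. Then $q$ is replaced by $q-1/(\kappa r)$, and $1/r$ by $2/r$. Subtracting the two relations gives $\rho/y=\kappa+o_P(1)$. In particular $1/(1-q\rho)\le2r$ whp.

Take $E=W-\kappa xx^{\mathsf T}/N$. Then $\langle\varphi,E\varphi\rangle=o_P(1)$ and $\|E\|\le3$ whp. By (16), $\|E\|_{HS}^2=O_P(r^{3/2})$. Therefore
$$\operatorname{tr}(EPEP)\le C\big(r^2\langle\varphi,E\varphi\rangle^2+r\|E\varphi\|^2+\|E\|_{HS}^2\big)=o_P(r^2).$$

**Step 5: conclusion.** By (20) and Cauchy–Schwarz, $\sum_{S\ne S'}x_Sx_{S'}|E_{SS'}|=o_P(r^2N)$. The sum
$$\sum_{A\ne B}x_Ax_B|K_{AB}-\kappa x_Ax_B/N|$$
exceeds this by at most the sum in (18) plus $[(\sum_Ax_A^2)^2-(\sum_Sx_S^2)^2]/N$. So it is $o_P(r^2N)$. This is (14) in probability.

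It remains to check uniform integrability of the sum in (14) divided by $V\chi^2$. Terms with a cluster smaller than $\eta\chi^2$ have total mean at most $C\sqrt\eta$, by (6). The remaining terms sum to at most $Y\sqrt Z+Y^2$, where $Y=\sum_A|A|^2/(V\chi)$ and $\chi^2Z$ is the sum in (15). This is uniformly integrable, because $Y\to1$ in $L^2$ and $\mathbb EZ$ is bounded. ∎

*Proof of Proposition 4.1.* Take the $t_1$-clusters as blobs, and use a green set of intensity $1/(\varepsilon V^{2/3})$. Condition on $A$ and $B$ being blobs. By BK, (6) and $t-t_1\le C/\chi$, they lie in distinct $t$-clusters that both contain green with probability at most $C|A||B|/(\chi^2V^{2/3})$. Up to a constant, this also bounds the probability that they lie in distinct clusters of size at least $\varepsilon V^{2/3}$.

The error $\Delta(A,B)-\kappa|A||B|/V$ is additive in each argument. So by (14), the expected sum of the absolute errors over pairs of large $t$-clusters is $o(V^{1/3})$. ∎

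**Corollary 4.3.** *At a window time $t$, let $A,B$ be distinct clusters of size at least $\varepsilon V^{2/3}$. Condition on the weighted graph $G_t$. The endpoints of a uniform edge between $A$ and $B$ can be coupled with independent uniform vertices of $A$ and $B$ so that the displacements, in tree distance, are $o_P(V^{1/3})$.*

*Proof.* Use the $t_\Lambda$-clusters as blobs. By (11), the blobs of size at least $\eta V^{2/3}$ carry almost all of $A$ and $B$ when $\eta$ is small. Apply Proposition 4.1 at both $t_\Lambda$ and $t$. The pair of blobs containing the endpoints then has a law within $o_P(1)$, in total variation, of two independent size-biased choices. By (8), all blobs have tree diameter at most $\Lambda^{-1/2}V^{1/3}$ whp as $\Lambda\to\infty$. ∎

## 5. The critical window

### 5.1 Coupling with a mean-field model

Fix $\Lambda$. Take as blobs the clusters at time $s=t_\Lambda$, put $\chi_0=V^{1/3}/\Lambda$, and consider links up to time $s+3/\chi_0$. By (11), choose $\eta=\eta(\Lambda)$ so that on average at most $\Lambda^{-3}V^{4/3}$ pairs have a route through a blob smaller than $\eta V^{2/3}$. Call these pairs *lost*, and call the other blobs *big*.

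The *length* of a route is its number of links plus the distances between its entry and exit points in its blobs. We treat graph distance and tree distance in the blobs simultaneously.

In the *ideal model*, links arrive at rate $\kappa/V$ between every two vertices in different big blobs. The numbers of big blobs and of ideal links are tight. By Proposition 4.1 and Corollary 4.3, we can couple the two models so that:

* whp, the same pairs of big blobs are linked at the same times;
* the lengths of corresponding routes differ by $o_P(V^{1/3})$, uniformly.

For the rest of this section, let $\Lambda=\Lambda_n\to\infty$ so slowly that these statements remain true and $\Lambda\le\log V$. Define
$$\sigma=\frac{\mathbb E_s|Q(o)|^2}{\chi_0^3},\qquad\mu=\frac1{\chi_0^2}\sum_v\mathbb E_s[d_{\mathcal T}(o,v);o\leftrightarrow v].$$
Define $\mu'$ in the same way using graph distance in $G_s$. Set
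$$v_n=\sigma^{-1/3}V^{2/3},\quad\omega_n=\frac V{\kappa v_n^2},\quad t_n^c=s+\frac1{\kappa\chi_0},\quad a_n=\frac{\mu v_n^2}V,\quad a_n'=\frac{\mu'v_n^2}V.$$
Write $t(\lambda)=t_n^c+\lambda\omega_n$. Everything below also allows $\lambda_n\to\lambda$.

By (1) and (6), $c\le\sigma\le1$. By BK, $\mu'\le\mu\le1$. A distance is at least the number of pivotal edges, so Russo's formula and (5) give $\mu'\ge s(1-\beta(s))$. If $m\to\infty$, then $\mu,\mu'\to1$ by Lemma 2.4.

In that case also $\sigma\to1$. Count the triples of vertices lying behind three bridges $zz_1,zz_2,zz_3$ with a common endpoint $z$. Each triple is counted at most once. Closing the bridges gives
$$\mathbb E|Q(o)|^2\ge s^3\,\mathbb E\Big[\prod_{i=1}^3|Q(z_i)|;\ Q(o),Q(z_1),Q(z_2),Q(z_3)\text{ distinct}\Big],$$
where the $z_i$ are independent uniform neighbours of $o$. Reveal these clusters in turn and use (1) and (3). This gives $\sigma\ge s^3\big(1-3\beta(s)-3(D^2T_s^3)(o,o)\big)\to1$.

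### 5.2 Masses

We use [Al, Proposition 4]. Join masses $x_i$ independently with probabilities $1-e^{-qx_ix_j}$, and put $\sigma_k=\sum_ix_i^k$. If $\sigma_3/\sigma_2^3\to1$, $q-1/\sigma_2\to\lambda$ and $\max_ix_i/\sigma_2\to0$, then the component masses converge in law to $\mathbf Z_\lambda$ in $\ell^2$.

The ideal model at time $t(\lambda)$ has $x_i=|i|/v_n$ and $q=v_n^2/(V\chi_0)+\lambda$. By (4) and the choice of $\eta$,
$$\sigma_2=(1+O_P(\Lambda^{-3/2}))\,V\chi_0/v_n^2\asymp1/\Lambda,\qquad\sigma_3=(1+o_P(1))\,V\sigma\chi_0^3/v_n^3.$$
By (8), $\max_ix_i=O_P(\Lambda^{-3/2})$. So the three conditions hold in probability.

Only $o_P(V^{4/3})$ pairs are lost. Merging blocks moves the ordered mass vector, in squared $\ell^2$ distance, by at most the increase in the sum of squares. Hence
$$\text{the cluster sizes of }G_{t(\lambda)},\text{ divided by }v_n,\text{ converge in law to }\mathbf Z_\lambda\text{ in }\ell^2.\tag{21}$$

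It follows that $t(\lambda)$ is a window time. At $t_*$, the variable $\sum|Q|^2/V^{4/3}$ has mean $b$ and bounded variance, while $\mathbf Z_\lambda\to0$ as $\lambda\to-\infty$. So $t_*\ge t(\lambda')$ for some fixed $\lambda'$. At $t_{\Lambda'}$ the mean is $1/\Lambda'$, so $t(0)\ge t_{\Lambda'}$ for some fixed $\Lambda'$.

### 5.3 Lengths of routes

Fix $t=t(\lambda)$ and a large $\vartheta$. For a route, let $N_\vartheta$ be its number of links heavier than $t(-\vartheta)$.

**Lemma 5.1.** *Let $\varepsilon>0$. Whp as $\vartheta\to\infty$, at most $\varepsilon V^{4/3}$ pairs have a route with*
$$\big|\text{tree length}/a_n-N_\vartheta/(\lambda+\vartheta)\big|>\varepsilon.$$
*The same holds for graph length, with $a_n'$.*

*Proof.* The two proofs are identical. Let $f(A)=\sum_{u,v\in A}d(u,v)$, and let $Y=\sum_Af(A)$, summed over blobs. Then $\mathbb EY=V\mu\chi_0^2$.

We first show that $Y$ is concentrated. Deleting a set $A$ does not change $d(u,v)$ unless the tree path meets $A$. For graph distance, use a uniformly chosen geodesic instead. By transitivity and Lemma 2.2, deleting $A$ therefore increases $\mathbb EY$ by at most $C|A|\chi_0^3$. Conditioning on one blob,
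$$\operatorname{Var}Y\le\mathbb E\sum_Af(A)^2+C\chi_0^3\,\mathbb E\sum_A|A|f(A)\le CV\chi_0^7=o((\mathbb EY)^2).$$
Here we used (1), Lemma 2.2 and Cauchy–Schwarz. The same tools show that blobs which are not big contribute negligibly to $Y$.

Let $S_2=\sum|A|^2$, summed over big blobs. Choose uniformly one of the $S_2$ ordered pairs of vertices lying in a common big blob. Given the blobs, their distance has mean $(1+o_P(1))\mu\chi_0$ and second moment $O_P(\chi_0^2)$.

We may ignore lost pairs and work in the ideal model. Drop the requirement that the blobs of a route be distinct. Given the blobs, the expected number of routes with $k$ links and a given property, summed over endpoints, is then at most
$$S_2\big((t-s)\kappa S_2/V\big)^k\,\mathbf P(\text{property}).\tag{22}$$
Under $\mathbf P$, the $k+1$ entry–exit pairs are independent uniform pairs as above, and the link weights are independent and uniform on $[s,t]$. Whp $S_2\le2V^{4/3}/\Lambda$ and $(t-s)\kappa S_2/V\le1+C/\Lambda$.

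Fix $K$, and first take $k\le K\Lambda$. The prefactors in (22) sum to at most $C_KV^{4/3}$. By Chebyshev's inequality, length$/a_n$ equals $k\chi_0V/v_n^2+o(1)$ with probability $1-o(1)$. The rescaled binomial variable $N_\vartheta/(\lambda+\vartheta)$ has this same mean up to $o(1)$, and variance at most $CK/(\lambda+\vartheta)$. This handles these routes as $\vartheta\to\infty$.

Now take $k>K\Lambda$. The summands are nonnegative and have bounded relative second moment. So the length is below $k\mu\chi_0/2$ with probability at most $e^{-ck}$, and such routes contribute $o(V^{4/3})$ to the sum of (22). Any other route has length at least $K\mu V^{1/3}/2$. By Lemma 2.3, whp as $K\to\infty$ there is none. ∎

Tree paths follow routes. Geodesics need not, but the next lemma shows that this makes no difference.

**Lemma 5.2.** *Let $u,v$ be uniform vertices in the $i$th largest $t$-cluster. The least graph length of a route from $u$ to $v$ is $d_{G_t}(u,v)+o_P(V^{1/3})$.*

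*Proof.* Put $\ell_0=V^{1/(3+\xi)}$ and fix a small $\varepsilon$. Let $Z$ be the set of vertices on $t$-open cycles with length in $[\ell_0,\varepsilon V^{1/3}]$.

A cycle with length in $[\ell,2\ell]$ is, with conditional probability at least $c$, already open at the time when $\chi=\ell$. At that time, choose four vertices on the cycle and apply BK. The expected number of vertices on such cycles is at most $C\operatorname{tr}T^4/\ell^3$, which is at most $C\ell$ for $\ell\ge\ell_0$ by Lemma 2.4. Summing over dyadic $\ell$ gives $\mathbb E|Z|\le C\varepsilon V^{1/3}$.

Choose a geodesic $\gamma$ from $u$ to $v$ using only the unweighted graph $G_t$. By Lemma 2.3, its number $N$ of edges heavier than $s$ is $O_P(\Lambda)$. Erase its loops at the level of blobs. We get a route whose entry and exit points $u_j,u_j'$ bound disjoint segments $\gamma_j$ of $\gamma$.

Let $\gamma_j'$ be a geodesic from $u_j$ to $u'_j$ inside their blob. By (8), whp $|\gamma_j|\le|\gamma_j'|\le\varepsilon V^{1/3}/2$. Cut $\gamma_j$ at its edges heavier than $s$. The pieces are geodesics of $G_s$, so we can choose $\gamma_j'$ to meet each piece in at most one subpath.

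Then the paths $\gamma_j'$ make at most $N$ excursions off the paths $\gamma_j$ in total. Each excursion closes a cycle of length at most $\varepsilon V^{1/3}$. So it is shorter than $\ell_0$ or lies in $Z$. The route therefore has length at most $|\gamma|+N\ell_0+|Z|$. The opposite inequality is trivial. ∎

### 5.4 Convergence

We use the following fact about Polish spaces. Suppose that for every $\varepsilon$, the law of $X_n$ is eventually within Prokhorov distance $\varepsilon$ of a law that does not depend on the graph sequence. Then $X_n$ converges in law to a limit that does not depend on the graph sequence. We call such a limit *universal*.

**Proposition 5.3.** *Fix $i$, and give the $i$ largest $t(\lambda)$-clusters their counting measures divided by $v_n$. With the metric $d_{\mathcal T}/a_n$, they have a universal joint GHP limit. The same holds with the metric $d_{G_t}/a_n'$.*

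*Proof.* Sample finitely many uniform vertices in each of these clusters. Contract every $t(-\vartheta)$-cluster to a point. The least $N_\vartheta$ over routes is the distance in the contracted graph. The value of $N_\vartheta$ on the tree route is the distance in the minimum spanning forest of the contracted graph.

Keep only the $t(-\vartheta)$-clusters of size at least $\eta v_n$. By (21) and Proposition 4.1, this finite weighted graph converges in law. Its masses $y_j$ come from $\mathbf Z_{-\vartheta}$, and its edges arrive at rates $y_jy_{j'}$ for a time $\lambda+\vartheta$. By (11), the truncation has a vanishing effect on the cluster masses and sampled distances as $\eta\to0$.

So for each $\vartheta$, the masses and the sampled contracted distances have a universal limit. Let $\vartheta\to\infty$. By Lemmas 5.1 and 5.2, the same holds for the rescaled true distances.

Now apply Theorem 3.1 with a large fixed parameter $\Lambda'$, writing $\chi=V^{1/3}/\Lambda'$ and $F=\Lambda'^{1/10}$. Let $x$ lie in a $t(\lambda)$-cluster larger than $F\chi^2$. The path $\gamma$ of (12) stays in that cluster, since otherwise $U(\gamma)$ would contain the whole cluster. So in either metric, the ball of radius $2F\chi$ about $x$ has at least $c_0\chi^2$ vertices.

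This lower mass bound holds for all $x$ at once, and $F\chi/V^{1/3}\to0$ as $\Lambda'\to\infty$. Hence each cluster is GHP-close to a large finite sample with its suitably weighted empirical measure, with probability close to one, uniformly in large $n$. ∎

*Proof of Theorem B.* For $K_n$, the constants $\kappa,\sigma,\mu'$ tend to 1. Comparing (21) with Aldous's theorem gives $t_n^c=1+o(n^{-1/3})$. So the universal limit for graph distance is $\mathcal G_\lambda$, by [ABG1, ABGM].

It remains to control the tails in $\ell^4$. For masses this follows from (21). By Lemma 2.1, the clusters of diameter at most $\varepsilon V^{1/3}$ have $\mathbb E\sum\operatorname{diam}^4\le C\varepsilon V^{4/3}$. By the last claim of that lemma, all clusters of larger diameter have size at least $\eta V^{2/3}$, whp as $\eta\to0$. So their ranks are tight. ∎

## 6. Proof of Theorem A

Let $\mathcal C$ be the largest $t(\lambda)$-cluster, viewed as a subtree of $\mathcal T$. Let $\nu$ and $\nu_\lambda$ be the uniform probability measures on $\mathcal T$ and $\mathcal C$. We show that, after dividing distances by $a_n$,
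$$d_{\rm GHP}\big((\mathcal T,\nu),(\mathcal C,\nu_\lambda)\big)\to0\quad\text{in probability as }n\to\infty\text{ and then }\lambda\to\infty.\tag{23}$$
By Proposition 5.3, $(\mathcal T,\nu)$ then has a universal limit. Taking $G=K_n$ identifies it as $\mathcal M$.

The second entry of $\mathbf Z_\lambda$ tends to 0 in probability as $\lambda\to\infty$ [Łu]. So by (21), for fixed $\varepsilon>0$,
$$\text{whp as }\lambda\to\infty,\quad\mathcal C\text{ is the only }t(\lambda)\text{-cluster of size at least }\varepsilon V^{2/3}.\tag{24}$$
Together with Theorem 3.1, this proves the Hausdorff part of (23).

For the measures, we must show that different typical vertices reach $\mathcal C$ independently. The next lemma uses the fact that edges passed over by an invasion are conditioned to be heavy. This fact also drives the heuristic of [JR] and the proof in [MSF].

**Lemma 6.1.** *Let $t=t_\Lambda$, $\chi=\chi(t)$, and $|A|\le\Lambda^{1/2}V^{2/3}$. Fix the weights inside $A$. Suppose that all other weights are independent and continuous. Suppose that they have their usual law on edges not touching $A$, and satisfy $\mathbb P(w_e<u)\le(u-t)_+/m$ for all $u$ on edges leaving $A$.*

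*Let $y$ be a uniform vertex. Whp as $\Lambda\to\infty$, uniformly in these data, $y$ is joined by a path of $\mathcal T$ avoiding $A$ to a $t$-cluster that is disjoint from $A$ and has size at least $c_0\chi^2/2$.*

*Proof.* Resample the edges touching $A$ to get i.i.d. weights $w'$. Apply Theorem 3.1 to $w'$. Among the paths from $y$ that it provides, choose $\gamma$ uniformly. Let $z$ be its endpoint and $B$ the $t$-cluster of $z$.

The law of $(w',y,\gamma)$ is invariant under automorphisms, and is independent of the original weights on the edges leaving $A$. By transitivity and Theorem 3.1, each of the following has expectation at most $CF\chi|A|/V\le C\Lambda^{-2/5}$ on the event of that theorem:

1. the number of vertices of $\gamma$ in $A$;
2. the fraction of vertices of $B$ whose tree path to $z$ meets $A$;
3. the number of edges $vu$ with $v\in U(\gamma)\setminus A$, $u\in A$ and $w_{vu}<h_\gamma(v)$.

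So whp the first and third are zero and the second is at most $1/2$. Then restoring the weights $w$ can only shrink the sets $U(e)$ for $e\in\gamma$. Hence $\gamma$ is still in the MST. The edges leaving $A$ are $t$-closed, so the $t$-cluster of $z$ avoids $A$ and contains at least half of $B$. ∎

For $x\notin\mathcal C$, let $\pi(x)$ be the first vertex of $\mathcal C$ on the tree path from $x$ to $\mathcal C$. Let $B(x)$ be the last $t(\lambda)$-cluster on this path before $\mathcal C$. The path enters $\mathcal C$ by the lightest edge between $B(x)$ and $\mathcal C$. Let $x,y$ be independent uniform vertices.

**Claim 1.** *For fixed $\lambda$, $|B(y)|\ge\eta V^{2/3}$ whp as $\eta\to0$.*

Condition on $A$ being a $t(\lambda)$-cluster with size between $\varepsilon V^{2/3}$ and $V^{2/3}/\varepsilon$. Lemma 6.1 applies for large $\Lambda$. The expected number of such clusters is bounded independently of $\Lambda$, so we may sum over $A$. Thus, whp as $\Lambda\to\infty$, the vertex $y$ is joined in $\mathcal T\setminus\mathcal C$ to a $t_\Lambda$-cluster $B$ of size at least $c_0\Lambda^{-2}V^{2/3}/2$.

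By (24), $B$ and $\mathcal C$ lie in one $t(\lambda')$-cluster, whp as $\lambda'\to\infty$. Take the $t(\lambda)$-clusters as blobs. Every pair in $B\times\mathcal C$ then has a route through $B(y)$. The claim follows from (11).

**Claim 2.** *$B(x)\ne B(y)$ whp as $\lambda\to\infty$.*

Run the invasion from $x$ until it has absorbed a $t_\Lambda$-cluster of size at least $c_0\chi(t_\Lambda)^2$. Let $A$ be the invaded set. By Theorem 3.1, $|A|\le2F\chi(t_\Lambda)^2\le V^{2/3}$ whp as $\Lambda\to\infty$.

Given the history of the invasion, the edges leaving $A$ have independent exponential weights, conditioned to exceed thresholds that are at least $t_\Lambda$. The edges not touching $A$ are unconditioned. By Lemma 6.1, $x$ and $y$ are therefore joined by disjoint tree paths to $t_\Lambda$-clusters of size at least $c_0\Lambda^{-2}V^{2/3}/2$.

By (24), both clusters lie in $\mathcal C$ whp as $\lambda\to\infty$. Then the paths from $x$ and $y$ to $\mathcal C$ are disjoint. If $B(x)=B(y)$, they would share their last edge. This proves the claim.

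**Conclusion.** Let $x_1,\dots,x_k$ be independent uniform vertices. Condition on the following:

* the $x_i$ and the weighted graph $G_{t(\lambda)}$;
* the weights of all edges not touching $\mathcal C$;
* for each other cluster $B$, the least weight of an edge between $B$ and $\mathcal C$.

This determines each $B(x_i)$. The edges attaining these least weights are conditionally independent, and each is uniform among the edges between its cluster and $\mathcal C$.

By Claims 1 and 2 and Corollary 4.3, we can therefore couple $\pi(x_1),\dots,\pi(x_k)$ with an i.i.d. sample $u_1,\dots,u_k$ from $\nu_\lambda$. Together with the Hausdorff estimate, this gives
$$\max_{i\le k}d_{\mathcal T}(x_i,u_i)/a_n\to0\quad\text{in probability as }n\to\infty\text{ and then }\lambda\to\infty.$$

By Theorem 3.1, for each $\varepsilon$ the tree $\mathcal T$ is covered by a tight number of balls of radius $\varepsilon a_n$. So for large $k$, not depending on $\lambda$, the empirical measures of $(x_i)$ and $(u_i)$ are Prokhorov-close to $\nu$ and $\nu_\lambda$, with probability close to one. Hence $\nu$ and $\nu_\lambda$ are Prokhorov-close. This proves (23) and Theorem A. ∎
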